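\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Adeles}{\mathbf A}
\newcommand{\GG}{\mathbf G}
\newcommand{\TT}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\nn}{\mathfrak n}
\newcommand{\half}{\tfrac12}
\newcommand{\Sha}{\mathrm{Sha}_{\mathrm{an}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\RO}{RO}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
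\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Square Classes of Central Values\\of Orthogonal Artin Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the square classes of central values of cohomological cusp forms on $\PGL(2)$ twisted by orthogonal Artin representations of any dimension. After an explicit normalization, which involves only the dimension, the determinant and the conductor of the twist, the central value is a square in the field generated by the Hecke eigenvalues and the character values. We work with Galois extensions which are unramified at infinity and at the level, which admit base change, and over which the form has analytic rank zero. As an application, the analytic order of the Tate--Shafarevich group of a rational elliptic curve over such a totally real field is a square whenever the Galois group has non-cyclic Sylow $2$-subgroups. For the remaining Galois groups, and for all subfields, the question reduces to curves over $\QQ$.

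The proof combines an induction theorem for orthogonal characters that preserves fields of values with a Galois equivariant normalization of toric periods.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The conjecture of Birch and Swinnerton-Dyer expresses a non-zero central value of the $L$-function of an elliptic curve through periods, local factors and the order of the Tate--Shafarevich group. By a theorem of Cassels \cite{cassels}, this order is a square if it is finite. The conjecture therefore predicts that a suitably normalized central value, the analytic order of the Tate--Shafarevich group, is the square of a rational number.

Waldspurger \cite{w81,w85} proved a statement of this kind for the quadratic twists of a cohomological cuspidal representation $\pi$ of $\PGL(2)$. If two quadratic characters agree at the bad places, then the ratio of the normalized central values is a square in the field of rationality $\QQ(\pi)$. Over function fields, Abdurrahman and Venkatesh \cite{av} found a cohomological formula for the square class of the central value of an unramified symplectic local system. They observe that their obstruction class vanishes on the tensor product of a symplectic group with an even special orthogonal group, and they raise the problem of extending the theory to number fields and to ramified representations.

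Over a number field the basic tensor products of this kind are the twists $\pi\otimes\rho$ by orthogonal Artin representations $\rho$. They include the $L$-functions of an elliptic curve over all finite extensions of its ground field. If $\rho$ has dimension one or two, Waldspurger's formulas express the central value through a period. For general $\rho$ no such formula is available, and $\rho$ is not known to be automorphic. To our knowledge the square class of these values has remained unknown, as has the squareness of the analytic order of the Tate--Shafarevich group over a general Galois extension. We answer both questions in analytic rank zero, for extensions which admit base change and are unramified at infinity and at the level.

\subsection*{Results for automorphic representations}
\addcontentsline{toc}{subsection}{Results for automorphic representations}

Let $\pi$ be a cohomological cuspidal representation of $\PGL_2$ over a number field $F$, of conductor $\nn$. We call a finite Galois extension $N/F$ \emph{admissible} for $\pi$ if the following conditions hold.
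\begin{itemize}
\item[(A)] All archimedean places of $F$ split completely in $N$, and the primes dividing $\nn$ are unramified in $N$.
\item[(B)] For every intermediate field $M$ with $\Gal(N/M)$ solvable, $\pi$ has a cuspidal base change $\pi_M$ to $M$.
\item[(C)] $L(\half,\pi_N)\neq0$.
\end{itemize}
If $F=\QQ$ and $N$ is totally real, then (B) is a theorem of Dieulefait \cite{dieulefait}. We write $\|\ff(\rho)\|$ for the absolute norm of the Artin conductor. Our main result is the following (cf.\ Theorem \ref{thm:main}).

\begin{introtheorem}\label{intro:main}
Let $N/F$ be admissible for $\pi$, and let $\rho$ be an orthogonal representation of $\Gal(N/F)$. Then
$$
\left(\frac{\|\ff(\rho)\|}{\|\ff(\det\rho)\|}\right)^{1/2}
\frac{L(\half,\pi\otimes\rho)}{L(\half,\pi)^{\dim\rho-1}\,L(\half,\pi\otimes\det\rho)}
$$
is the square of a non-zero element of the field $\QQ(\pi,\rho)$ generated over $\QQ(\pi)$ by the values of the character of $\rho$.
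\end{introtheorem}

The representation $\rho$ need not have a model over $\QQ(\pi,\rho)$, and its ramification away from $\nn\infty$ is arbitrary. For example, let $E/\QQ$ be an elliptic curve and let $\rho$ be an irreducible three-dimensional representation of the Galois group of an admissible $A_5$-extension of $\QQ$. Then $\|\ff(\rho)\|^{1/2}L(E,\rho,1)/L(E,1)^3$ is a square in $\QQ(\sqrt5)$.

\subsection*{Results for elliptic curves}
\addcontentsline{toc}{subsection}{Results for elliptic curves}

Write $\Sha(E/M)$ for the analytic order of the Tate--Shafarevich group of $E$ over $M$, defined in \eqref{eq:sha} and extended multiplicatively to products of fields. We prove (cf.\ Theorem \ref{thm:sha} and Corollary \ref{cor:sha}):

\begin{introtheorem}\label{intro:sha}
Let $E/\QQ$ be an elliptic curve. Let $N$ be a totally real Galois number field, unramified at the primes of bad reduction, with $L(E/N,1)\neq0$.
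\begin{itemize}
\item[(a)] For every subfield $M\subseteq N$, of degree $n$ and discriminant $D$, the quotient
$$
\frac{\Sha(E/M)}{\Sha(E/\QQ)^{n-2}\cdot\Sha\bigl(E/\,\QQ[x]/(x^2-D)\bigr)}
$$
is the square of a rational number.
\item[(b)] If the Sylow $2$-subgroups of $\Gal(N/\QQ)$ are not cyclic, in particular if $\Gal(N/\QQ)$ is not solvable, then $\Sha(E/N)$ is the square of a rational number.
\end{itemize}
\end{introtheorem}

The recent preprint \cite{openai} establishes the Birch--Swinnerton-Dyer formula over $\QQ$ in analytic rank zero. If we admit that result, then (a) shows that $\Sha(E/M)$ is a square for \emph{every} subfield $M$ of $N$, whatever the Galois group. Theorems \ref{intro:main} and \ref{intro:sha} do not depend on it. We also treat Galois CM fields which contain an imaginary quadratic field.

These results cover only part of the general problem raised in \cite{av}. We do not treat primes which divide both conductors, and we need non-vanishing over all of $N$, not just for the twist by $\rho$. We prove neither the integrality of $\Sha$ nor the finiteness of the Tate--Shafarevich group.

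\subsection*{Methods of proof and outline of the paper}
\addcontentsline{toc}{subsection}{Methods of proof and outline of the paper}

The induction theorems of Serre \cite{serre71} and Deligne \cite{deligne76} reduce orthogonal characters to quadratic characters, dihedral characters and characters of the form $\psi+\bar\psi$. For square classes this reduction is not enough. The dihedral characters that occur have larger fields of values than $\rho$, and a number which is a square in the larger field need not be one in $\QQ(\pi,\rho)$.

In section \ref{sec:induction} we prove an induction theorem over a prescribed field of values. It requires a third family of generators, which compare a dihedral character $\chi$ with its $2$-primary part $\chi_2$. In section \ref{sec:values} we introduce the normalized central values and settle the characters $\psi+\bar\psi$ by means of the functional equation.

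Section \ref{sec:toric} deals with the other two families. Ratios of toric periods give square roots $r(\chi)$ of the dihedral values, and these are equivariant for the Galois action on coefficients. To descend them we must also control the action of automorphisms of the field of definition of the torus. By multiplicity one, such an automorphism changes $r$ by a sign which is a \emph{character} of $\chi$. This sign cancels in $r(\chi)/r(\chi_2)$, which is exactly what the third family requires. Section \ref{sec:applications} contains the proofs of the main theorems.

\subsection*{Related work}
\addcontentsline{toc}{subsection}{Related work}

Our analytic input is Waldspurger's formula for toric periods \cite{w85}, together with his method of proving their rationality through cohomology. Explicit versions are due to Gross \cite{gross}, to Popa \cite{popa} for real quadratic fields, and to Cai, Shu and Tian \cite{cst} in general. The local computation in Lemma \ref{lem:local} is of the kind carried out in \cite{cst}. Bertolini and Darmon \cite{bd} used toric periods, and their behaviour under $\chi\mapsto\chi^{-1}$, to study square roots of dihedral values. The strategy of reducing a statement on orthogonal representations to the dihedral case goes back to \cite{serre71,fq,deligne76}, and Lemma \ref{lem:wr} is a classical argument of Witt and Roquette \cite{roquette}.

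For twists by Dirichlet characters the consequences of the functional equation are well known, see \cite{fkk}. Dokchitser, Evans and Wiersema \cite{dew} pose the problem of finding a formula for Artin twists of elliptic curves. They derive the rationality, the sign and the norm of these values from standard conjectures, and our normalization is modelled on theirs. The work of T.\ and V.\ Dokchitser \cite{dd} on Birch--Swinnerton-Dyer quotients modulo squares concerns relations between permutation representations, in which the $L$-values cancel. In Theorem \ref{intro:sha} they do not cancel.

\section*{Notation and Conventions}
\addcontentsline{toc}{section}{Notation and Conventions}

For a finite group $H$ we write $R(H)$ for the ring of virtual complex characters and $\RO(H)$ for the subgroup generated by the characters of real representations. Its elements are called orthogonal. We let $\RO^0(H)$ be the subgroup of elements of degree $0$ and trivial determinant. If $k\subseteq\CC$ is a number field, a subscript $k$ restricts to characters with values in $k$. The field generated over $k$ by the values of $\theta$ is $k(\theta)$, and $\Tr_{k(\theta)/k}\theta$ is the sum of the conjugates of $\theta$ over $k$. A linear character $\chi$ is uniquely the product of a character $\chi_2$ of $2$-power order and a character of odd order. The formula
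\begin{equation}\label{eq:det}
\det\Ind\theta=(\det\Ind1)^{\theta(1)}\cdot(\det\theta\circ\Ver),
\end{equation}
where $\Ver$ is the transfer, shows that induction preserves $\RO^0$.

Linear characters of Galois groups are identified with Hecke characters. Automorphic $L$-functions have centre $\half$ and do not include archimedean factors. The Artin root number of $\theta$ is $W(\theta)$. By a base change we mean an automorphic representation whose local parameters at all places are obtained by restriction.

A cuspidal representation $\pi$ of $\PGL_2(\Adeles_F)$ is cohomological if $\pi_\infty\otimes V$ has non-zero relative Lie algebra cohomology for an irreducible algebraic representation $V$. For $F=\QQ$ these are the representations generated by newforms of even weight and trivial character. By \cite[Th\'eor\`eme 3.13]{clozel}, for $\sigma\in\Aut(\CC)$ the twist $\pi_f^\sigma$ of the finite part belongs to a cuspidal representation which is cohomological for $V^\sigma$, and the field of rationality $\QQ(\pi)$ of $\pi_f$ is a number field. Complex conjugation fixes $\QQ(\pi)$ pointwise, since $\pi$ is unitary and self-dual.

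\section{Orthogonal Characters over Number Fields}\label{sec:induction}

In this section $k\subseteq\CC$ is any number field.

\subsection{Elementary characters}

Let $A$ be a subgroup of index two in a finite group $A'$, and let $\tau\in A'\setminus A$. We call a linear character $\chi$ of $A$ \emph{dihedral} for $A'$ if $\chi\circ\Ver=1$, that is, if $\chi^\tau=\chi^{-1}$ and $\chi(\tau^2)=1$. In this case $\Ind_A^{A'}\chi$ is orthogonal and has the same determinant as $\Ind_A^{A'}1$. The dihedral characters form a group, so $\chi_2$ is dihedral if $\chi$ is.

\begin{definition}\label{def:elementary}
A virtual character $\theta$ of a finite group $U$ is \emph{elementary} if it has one of the following forms.
\begin{itemize}
\item[(I)] $\theta=\rho+\bar\rho-2\rho(1)\cdot1$, where $\rho$ is irreducible.
\item[(II)] $\theta=\Ind_A^U(\chi-1)$, where $[U:A]=2$ and $\chi$ is dihedral for $U$.
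\item[(III)] $\theta=\Ind_A^U(\chi-\chi_2)$, where $A\subseteq A'$ are normal subgroups of $U$ with $[A':A]=2$, the character $\chi$ is dihedral for $A'$, and $\Ind_A^U\chi$ is irreducible.
\end{itemize}
\end{definition}

Elementary characters lie in $\RO^0(U)$. For a finite group $H$ let
$$
J_k(H)\subseteq\RO^0_k(H)
$$
be the subgroup generated by the characters $\Ind_U^H\Tr_{k(\theta)/k}\theta$, where $U\subseteq H$ is solvable and $\theta$ is an elementary character of $U$. These subgroups are preserved by induction, and by inflation along surjections of solvable groups. For a finite extension $k'/k$, transitivity of traces gives
\begin{equation}\label{eq:trace}
\Tr_{k'/k}J_{k'}(H)\subseteq J_k(H).
\end{equation}
Let $S(H)$ be the subgroup of $\RO_k(H)$ generated by the homomorphisms $H\to\{\pm1\}$.

\begin{lemma}\label{lem:degreetwo}
Let $H$ be solvable.
\begin{itemize}
\item[(a)] If $\vartheta$ is the character of a real representation of dimension two and has values in $k$, then $\vartheta-1-\det\vartheta\in J_k(H)$.
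\item[(b)] $S(H)\cap\RO^0(H)\subseteq J_k(H)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\det\vartheta=1$, then $H$ acts by rotations and $\vartheta-2$ is of type (I). Otherwise let $A$ be the kernel of $\det\vartheta$ and write $\vartheta|_A=\chi+\chi^{-1}$. The elements outside $A$ act as reflections. Hence $\chi$ is dihedral, $\vartheta=\Ind_A^H\chi$, and $\vartheta-1-\det\vartheta$ is of type (II). This proves (a).

Applied to $\vartheta=\eta+\eta'$, part (a) shows that $\eta\mapsto\eta-1$ is a homomorphism from $\operatorname{Hom}(H,\{\pm1\})$ to $\RO_k(H)/J_k(H)$. So an element $\theta\in S(H)$ of degree $0$ is congruent to $\det\theta-1$, and (b) follows.
\end{proof}

\subsection{Hyperelementary groups}

A group $H$ is $2$-hyperelementary if it has a cyclic normal subgroup $C$ of odd order such that $H/C$ is a $2$-group. Such a group is supersolvable.

\begin{lemma}[Witt, Roquette]\label{lem:wr}
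Let $\rho$ be an irreducible character of a $2$-hyperelementary group $H$. There are a subgroup $U\subseteq H$, a normal subgroup $A$ of $U$ containing $C$, and a linear character $\chi$ of $A$, such that $\rho'=\Ind_A^U\chi$ has the following properties:
\begin{itemize}
\item[(a)] $\Ind_U^H\rho'=\rho$ and $\QQ(\rho')=\QQ(\rho)$.
\item[(b)] Every abelian normal subgroup of $U/\ker\rho'$ is cyclic.
\item[(c)] $\ker\chi=\ker\rho'$, and $U/A$ acts faithfully on the cyclic group $A/\ker\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
Among all pairs of a subgroup $U$ and a character $\rho'$ of $U$ satisfying (a), choose one with $U$ minimal. Put $\bar U=U/\ker\rho'$.

Let $Z$ be an abelian normal subgroup of $\bar U$ and let $\chi$ be a constituent of $\rho'|_Z$. Let $I$ be the stabilizer of $\chi$ and $I'\supseteq I$ the normalizer of $\ker\chi$. By Clifford theory $\rho'$ is induced from a unique irreducible character $\xi$ of $I$ lying over $\chi$. Suppose that $\sigma\in\Aut(\CC)$ fixes $\rho'$. Then $\chi^\sigma=\chi^u$ for some $u\in\bar U$, and $u\in I'$ because $\chi^\sigma$ and $\chi$ have the same kernel. The uniqueness of $\xi$ gives $\xi^\sigma=\xi^u$, so $\sigma$ fixes $\Ind_I^{I'}\xi$. Thus $\Ind_I^{I'}\xi$ has the same field of values as $\rho'$, and minimality forces $I'=\bar U$. All constituents of $\rho'|_Z$ then have the same kernel. Since $\rho'$ is faithful on $\bar U$, the character $\chi$ is faithful and $Z$ is cyclic. This proves (b).

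Now take for $Z$ a maximal abelian normal subgroup, and let $A$ be its preimage in $U$. As $\bar U$ is supersolvable, $Z$ is its own centralizer. Hence $I=Z$, so that $\rho'=\Ind_A^U\chi$ and (c) holds. Finally $[H:A]=\rho(1)$ divides $[H:C]$ by It\^o's theorem. It is thus a power of $2$, and $C\subseteq A$.
\end{proof}

\begin{proposition}\label{prop:hyper}
If $H$ is $2$-hyperelementary, then $\RO_k^0(H)=J_k(H)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:degreetwo} (b) it suffices to prove
\begin{equation}\label{eq:span}
\RO_k(H)=J_k(H)+S(H).
\end{equation}
The Galois group permutes the characters $\rho$ of the irreducible real representations, and the sums $\Tr_{k(\rho)/k}\rho$ generate $\RO_k(H)$. By \eqref{eq:trace} it is enough to show that $\rho\in J_k(H)+S(H)$ whenever $k$ contains $\QQ(\rho)$. If $\rho$ is not absolutely irreducible, then $\rho-\rho(1)\cdot1$ is of type (I). So assume that $\rho$ is absolutely irreducible, and take $U,A,\chi,\rho'$ from Lemma \ref{lem:wr}. An irreducible orthogonal character cannot be induced from a symplectic one. In particular the real-valued irreducible character $\rho'$ is orthogonal.

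Suppose first that $H$ is a $2$-group. A $2$-group all of whose abelian normal subgroups are cyclic is cyclic, dihedral, semidihedral or generalized quaternion \cite{roquette}. Therefore $\rho'(1)\leq2$, and $\rho'\in J_k(U)+S(U)$ by Lemma \ref{lem:degreetwo} (a). Choose a chain $U=U_0\subseteq\dots\subseteq U_m=H$ with successive indices two. By the same lemma, induction maps $S(U_i)$ into $J_k(U_{i+1})+S(U_{i+1})$. Hence $\rho\in J_k(H)+S(H)$. This proves \eqref{eq:span} for $2$-groups.

For general $H$ it follows that $J_k(H)+S(H)$ contains all elements of $\RO_k(H)$ which factor through $H/C$. If $\chi=\chi_2$, then $\rho$ is such an element. Assume $\chi\neq\chi_2$. Since $\rho'$ is real-valued, there is $\tau\in U$ with $\chi^\tau=\chi^{-1}$. By Lemma \ref{lem:wr} (c) the quotient $U/A$ is abelian, and $A'=\langle A,\tau\rangle$ is a normal subgroup of $U$ in which $A$ has index two. We have $\chi(\tau^2)=\pm1$, and the value $-1$ would make $\Ind_A^{A'}\chi$ symplectic. So $\chi$ is dihedral, and $\Ind_A^U(\chi-\chi_2)$ is of type (III).

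This character has values in $k$. Indeed, for $\sigma\in\Aut(\CC/k)$ we have $\chi^\sigma=\chi^u$ with $u\in U$, and then also $\chi_2^\sigma=\chi_2^u$. Consequently
$$
\rho\equiv\Ind_A^H\chi_2\pmod{J_k(H)}.
$$
The right hand side lies in $\RO_k(H)$ and factors through $H/C$.
\end{proof}

\subsection{The induction theorem}

\begin{theorem}\label{thm:induction}
For every finite group $G$ there is an odd integer $m$ with
$$
m\cdot\RO^0_k(G)\subseteq J_k(G).
$$
\end{theorem}

\begin{proof}
By the Witt--Berman induction theorem over $\QQ$ at the prime $2$ \cite[\S12.6]{serre77}, there are an odd integer $m$, $2$-hyperelementary subgroups $H_i$, and virtual characters $\xi_i$ of rational representations of $H_i$, with $m\cdot1=\sum_i\Ind_{H_i}^G\xi_i$. For $\theta\in\RO^0_k(G)$ we obtain
$$
m\theta=\sum_i\Ind_{H_i}^G(\xi_i\cdot\theta|_{H_i}).
$$
Each $\xi_i\cdot\theta|_{H_i}$ lies in $\RO_k^0(H_i)$, so Proposition \ref{prop:hyper} applies.
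\end{proof}

\section{Normalized Central Values}\label{sec:values}

From now on $N/F$ is admissible for $\pi$, and $G=\Gal(N/F)$. The letter $\sigma$ denotes an element of $\Aut(\CC/\QQ(\pi))$.

\subsection{Admissible extensions}

\begin{remark}\label{rmk:bc}
By \cite[Theorem 1.2]{dieulefait}, the Galois representations of a newform of weight at least two, restricted to any totally real field, are those of a Hilbert newform. Together with local-global compatibility \cite{carayol,taylor} this gives (B) for $F=\QQ$ and $N$ totally real. For arbitrary $F$ and nilpotent $G$, condition (B) follows from cyclic base change \cite{langlands} as soon as $\pi_N$ is cuspidal.
\end{remark}

\begin{lemma}\label{lem:basechange}
Let $H\subseteq G$ be solvable and $M=N^H$.
\begin{itemize}
\item[(a)] The representation $\pi_M$ is cohomological, has trivial central character and conductor $\nn\OO_M$, and $\QQ(\pi_M)\subseteq\QQ(\pi)$.
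\item[(b)] $L(\half,\pi_M\otimes\psi)\neq0$ for every linear character $\psi$ of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
The first three assertions of (a) are local and follow from (A). The unramified Hecke eigenvalues of $\pi_M$ are integral polynomials in those of $\pi$. The last assertion of (a) thus follows from strong multiplicity one.

If $M\subseteq M'\subseteq N$ and $M'/M$ is cyclic, then $L(s,\pi_{M'})$ is the product of the entire functions $L(s,\pi_M\otimes\psi)$ over the characters $\psi$ of $\Gal(M'/M)$. Descending from $N$ in cyclic steps, we see from (C) that $L(\half,\pi_M)\neq0$ for every solvable $H$. Applying this to $\ker\psi$ and using the factorization once more, we obtain (b).
\end{proof}

For any subgroup $H\subseteq G$ and $\theta\in R(H)$ put $L_H(s,\theta)=L(s,\pi\otimes\Ind_H^G\theta)$. By Brauer's theorem and Lemma \ref{lem:basechange}, this function is meromorphic, and it is holomorphic and non-zero at $\half$. Regarding $\theta$ as an Artin character over $N^H$, we define
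$$
\Lambda_H(\theta)=\|\ff(\theta)\|^{1/2}\,\frac{L_H(\half,\theta)}{L_H(\half,1)^{\theta(1)}},
\qquad
a_H(\theta)=W(\theta)^{-1}\Lambda_H(\theta).
$$
Both are homomorphisms $R(H)\to\CC^\times$ and take the value $1$ on the trivial character. By the induction formulas for conductors and root numbers, both are \emph{inductive in degree zero}: if $U\subseteq H$ and $\theta\in R(U)$ has degree $0$, then $\Lambda_H(\Ind_U^H\theta)=\Lambda_U(\theta)$, and likewise for $a$.

\subsection{Galois equivariance}

We use the algebraicity theorem of Shimura \cite{shimura} and Hida \cite{hida}, see also \cite{raghuram}, in the following form. Let $\Pi$ be a cohomological cuspidal representation of $\PGL_2$ over a number field, with $L(\half,\Pi)\neq0$. For a Hecke character $\psi$ of finite order which is trivial at infinity, let $g(\psi)=W(\psi)\|\ff(\psi)\|^{1/2}$ be its Gauss sum. Then the map
\begin{equation}\label{eq:shimura}
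\psi\longmapsto\frac{L(\half,\Pi\otimes\psi)}{g(\psi)\,L(\half,\Pi)}
\end{equation}
commutes with $\Aut(\CC/\QQ(\Pi))$.

\begin{proposition}\label{prop:equivariance}
Let $H\subseteq G$, $M=N^H$ and $\theta\in R(H)$. Then
\begin{itemize}
\item[(a)] $\sigma(a_H(\theta))=a_H(\theta^\sigma)$.
\item[(b)] $a_H(\theta)=(\det\theta)(\nn\OO_M)\cdot a_H(\bar\theta)$.
\item[(c)] If $\theta$ is orthogonal, then $\sigma(\Lambda_H(\theta))=\Lambda_H(\theta^\sigma)$.
\end{itemize}
\end{proposition}

\begin{proof}
By Brauer's theorem in degree zero \cite[Proposition 1.5]{deligne73}, $\theta-\theta(1)\cdot1$ is an integral combination of characters $\Ind_U^H(\psi-1)$ with $U$ nilpotent and $\psi$ linear. The function $\theta\mapsto(\det\theta)(\nn\OO_M)$ is inductive in degree zero by \eqref{eq:det}, since transfer corresponds to extension of ideals. For (a) and (b) we may therefore assume that $H$ is solvable and that $\theta=\psi$ is linear.

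In this case $a_H(\psi)$ is $\|\ff(\psi)\|$ times the quotient \eqref{eq:shimura} for $\Pi=\pi_M$, which gives (a). As $\psi$ is trivial at infinity and its conductor is prime to $\nn$, we have
$$
\varepsilon(\half,\pi_M\otimes\psi)=\varepsilon(\half,\pi_M)\,\psi(\nn\OO_M)\,W(\psi)^2.
$$
Here $\varepsilon(\half,\pi_M)=1$, because $L(\half,\pi_M)\neq0$. The functional equation and $W(\bar\psi)=W(\psi)^{-1}$ now give (b).

Statement (c) follows from (a) and the theorem of Fr\"ohlich and Queyrut \cite{fq} that orthogonal characters have root number $1$.
\end{proof}

\subsection{Characters of type (I)}

\begin{proposition}\label{prop:hyperbolic}
Let $\theta$ be an elementary character of type {\rm(I)} of a subgroup $H\subseteq G$. Then $\Lambda_H(\theta)$ is a square in $\QQ(\pi,\theta)$.
\end{proposition}

\begin{proof}
Put $M=N^H$. Since $a_H$ does not vanish, Proposition \ref{prop:equivariance} (b) shows that $\eta(\nn\OO_M)=1$ for all $\eta:H\to\{\pm1\}$. Hence the image of $\nn\OO_M$ in $H^{\rm ab}$ is a square, say $h^2$. For irreducible $\rho$ put
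$$
y(\rho)=(\det\rho)(h)^{-1}a_H(\rho).
$$
By the same proposition, $y(\bar\rho)=y(\rho)$ and $\sigma(y(\rho))=y(\rho^\sigma)$. For $\theta=\rho+\bar\rho-2\rho(1)\cdot1$ we get
$$
y(\rho)^2=y(\rho)y(\bar\rho)=a_H(\rho)a_H(\bar\rho)=\Lambda_H(\theta).
$$
If $\sigma$ fixes $\theta$, then $\rho^\sigma\in\{\rho,\bar\rho\}$, so $\sigma$ fixes $y(\rho)$.
\end{proof}

\section{Square Roots of Dihedral Values}\label{sec:toric}

In this section we fix a solvable subgroup $A'\subseteq G$ and a subgroup $A\subseteq A'$ of index two. We put
$$
M=N^{A'},\qquad K=N^A,\qquad\Pi=\pi_M,\qquad\Adeles=\Adeles_M,
$$
and let $\TT$ be the torus $K^\times/M^\times$ over $M$. Let $X$ be the finite group of characters of $A$ which are dihedral for $A'$. By class field theory its elements are characters of $\TT(M)\backslash\TT(\Adeles)$. We shall prove

\begin{theorem}\label{thm:root}
There is a function $r:X\to\CC^\times$ with the following properties:
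\begin{itemize}
\item[(a)] $r(\chi)^2=\Lambda_A(\chi)$.
\item[(b)] $\sigma(r(\chi))=r(\chi^\sigma)$ and $r(\chi^{-1})=r(\chi)$.
\item[(c)] If $\gamma\in G$ normalizes $A$ and $A'$, then
$$
\frac{r(\chi^\gamma)}{r(\chi_2^\gamma)}=\frac{r(\chi)}{r(\chi_2)}.
$$
\end{itemize}
\end{theorem}

We call a finite place of $M$ \emph{bad} if it divides $\nn$, and \emph{good} otherwise. By (A) the archimedean places split in $K$, and every $\chi\in X$ is trivial there. At a bad place $v$ both $K/M$ and $\chi$ are unramified. If such a $v$ is inert, it follows that $\chi_v=1$.

\subsection{Test vectors}\label{sec:test}

We recall the theorem of Tunnell and Saito \cite{tunnell,saito}. For each place $v$ there is exactly one quaternion algebra $B_v\supseteq K_v$ such that $\Pi_v$ transfers to $B_v^\times$ and the transfer has a non-zero $\TT(M_v)$-invariant linear form. This form is unique up to scalars. The algebra $B_v$ is split if $v$ splits in $K$ or if $\Pi_v$ is unramified. The number of non-split $B_v$ is even if and only if $\varepsilon(\half,\pi_K)=1$.

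Since $L(\half,\pi_K)\neq0$, the $B_v$ come from a quaternion algebra $B\supseteq K$ over $M$. Let $\GG=B^\times/M^\times$, viewed as an algebraic group, and let $\Pi^B$ be the Jacquet--Langlands transfer of $\Pi$. For $\varphi\in\Pi^B$ and $\chi\in X$ put
$$
P_\chi(\varphi)=\int_{\TT(M)\backslash\TT(\Adeles)}\varphi(t)\chi(t)\,dt.
$$
We choose compact subgroups $\mathcal K_v\subseteq\GG(M_v)$ at the finite places as follows.
\begin{itemize}
\item[(i)] If $v$ is good, choose an isomorphism $B_v\cong\End_{M_v}(K_v)$ extending the regular representation of $K_v$. It is unique up to conjugation by $\TT(M_v)$. For $c\geq0$ let $\OO_{v,c}=\OO_{M_v}+\varpi_v^c\OO_{K_v}$, and let $x_{v,c}$ be the vertex of the tree of $\GG(M_v)$ given by this lattice. Let $\mathcal K_v$ be the stabilizer of $x_{v,0}$. For almost all $v$ we require $\End(\OO_{v,0})$ to be the completion of a fixed order of $B$.
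\item[(ii)] If $v$ is bad and split, identify $B_v$ with the matrix algebra in such a way that $K_v$ is the diagonal. Let $\mathcal K_v$ be the image of $\Gamma_0(\nn\OO_{M_v})$.
\item[(iii)] If $v$ is bad and inert, let $\mathcal K_v=\TT(M_v)$.
\end{itemize}
In each case the $\mathcal K_v$-fixed vectors in $\Pi^B_v$ form a line. Let $\varphi_f$ span the line in $\Pi_f^B$ fixed by $\mathcal K=\prod_v\mathcal K_v$. Let $\varphi_\infty$ be a pure tensor on which the $\TT(M_\infty)$-invariant linear form does not vanish, and put $\varphi=\varphi_\infty\otimes\varphi_f$.

For good $v$ let $U_{v,c}$ be the image of $\OO_{v,c}^\times$ in $\TT(M_v)$. This is the stabilizer of $x_{v,c}$. For $\chi\in X$ let $c_v(\chi)$ be the least $c$ such that $\chi_v$ is trivial on $U_{v,c}$. Choose $g_\chi\in\GG(\Adeles_f)$ which maps $x_{v,0}$ to $x_{v,c_v(\chi)}$ at the good places with $c_v(\chi)>0$, and is trivial elsewhere. The vector
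$$
\varphi_\chi=\Pi^B(g_\chi)\varphi
$$
does not depend on this choice, and it depends on $\chi$ only through $\ker\chi$. We shall see that $P_1(\varphi)\neq0$, and we define
\begin{equation}\label{eq:z}
z(\chi)=\prod_{v\ \rm good}[U_{v,0}:U_{v,c_v(\chi)}]\cdot\frac{P_\chi(\varphi_\chi)}{P_1(\varphi)}.
\end{equation}

\subsection{Local integrals}

Fix invariant Hermitian inner products, and put
$$
\alpha_v(\phi_v,\chi_v)=L_v(\half,\pi_K\otimes\chi)^{-1}\int_{\TT(M_v)}\langle\Pi^B_v(t)\phi_v,\phi_v\rangle\chi_v(t)\,dt.
$$
Here $L_v$ is the product of the Euler factors above $v$, and is omitted for $v\mid\infty$. The integral converges absolutely. Waldspurger's formula \cite{w85}, \cite[Theorem 1.4]{yzz} states that for pure tensors $\phi\in\Pi^B$
\begin{equation}\label{eq:waldspurger}
|P_\chi(\phi)|^2=b\cdot L(\half,\pi_K\otimes\chi)\prod_v b_v\,\alpha_v(\phi_v,\chi_v).
\end{equation}
The non-zero constants $b$ and $b_v$ do not depend on $\phi$ or $\chi$, and almost all factors of the product equal $1$.

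If $v$ splits, then $\chi_v$ is a character $\mu$ of $\TT(M_v)=M_v^\times$. In the Kirillov model, with its $L^2$ inner product, we have
\begin{equation}\label{eq:kirillov}
\int_{\TT(M_v)}\langle\Pi_v(t)\phi_v,\phi_v\rangle\chi_v(t)\,dt=\Bigl|\int_{M_v^\times}\phi_v(t)\mu(t)\,d^\times t\Bigr|^2.
\end{equation}
If $v$ is finite, $\phi_v$ is the new vector and $\mu$ is unramified, the right hand side is $|L(\half,\Pi_v\otimes\mu)|^2$ times a non-zero constant independent of $\mu$. So in this case $\alpha_v(\phi_v,\chi_v)$ is non-zero and independent of $\chi_v$.

\begin{lemma}\label{lem:local}
Let $v$ be good, with residue field of order $q$. Let $\chi\in X$ and $c=c_v(\chi)$. Write $\phi_j$ for a unit vector fixed by the stabilizer of $x_{v,j}$ in $\GG(M_v)$. Then
$$
\alpha_v(\phi_c,\chi_v)=q^c\,[U_{v,0}:U_{v,c}]^{-2}\,\alpha_v(\phi_0,1)\neq0,
$$
and the part of $\ff(\chi)$ above $v$ has norm $q^{2c}$.
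\end{lemma}

\begin{proof}
We drop $v$ from $x_{v,j}$ and $U_{v,j}$. Let $\eta$ be the character of $K_v/M_v$, let $\beta^{\pm1}$ be the Satake parameters of $\Pi_v$, and put $\lambda=q^{1/2}(\beta+\beta^{-1})$. Then $\langle\Pi_v(t)\phi_j,\phi_j\rangle=\Phi(d(x_j,tx_j))$, where $d$ is the distance in the tree and the spherical function $\Phi$ satisfies
$$
\Phi(0)=1,\qquad(q+1)\Phi(1)=\lambda,\qquad q(q+1)\Phi(2)=\lambda^2-q-1.
$$
Put
$$
\kappa=1-\Phi(2)=\frac{(1-\beta^2q^{-1})(1-\beta^{-2}q^{-1})}{1+q^{-1}}.
$$
This is non-zero because $\Pi_v$ is generic. We first show that for $c=0$
\begin{equation}\label{eq:czero}
\alpha_v(\phi_0,\chi_v)=\kappa\,\vol(U_0)/L(1,\eta).
\end{equation}
If $v$ is inert, the integral is $\vol(U_0)$ and $L_v^{-1}=\kappa(1+q^{-1})$. If $v$ splits, we use \eqref{eq:kirillov}: for $\vol(U_0)=1$, the spherical vector with Mellin transform $L(\half,\Pi_v\otimes\mu)$ has squared norm $L(1,\eta)/\kappa$. If $v$ ramifies, then $U_0$ has index two in $\TT(M_v)$. The other coset moves $x_0$ to a neighbour, and $\chi_v$ takes a value $e=\pm1$ on it. So the integral equals
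$$
\vol(U_0)(1+e\Phi(1))=\vol(U_0)\,\frac{(1+e\beta q^{-1/2})(1+e\beta^{-1}q^{-1/2})}{1+q^{-1}},
$$
while $L_v^{-1}=(1-e\beta q^{-1/2})(1-e\beta^{-1}q^{-1/2})$ and $L(1,\eta)=1$. This proves \eqref{eq:czero}.

Now let $c\geq1$. Then $\chi$ is ramified at all places above $v$, and $L_v=1$. The orbit $\TT(M_v)x_0$ is the vertex set of a subtree, namely a point, an edge or a line. The path $x_0,x_1,\dots,x_c$ is a geodesic which leaves this subtree at $x_0$. Hence
$$
d(x_c,tx_c)=2+d(x_{c-1},tx_{c-1})\qquad\text{for }t\notin U_c,
$$
and for all $t$ we get
$$
\Phi(d(x_c,tx_c))=\Phi\bigl(2+d(x_{c-1},tx_{c-1})\bigr)+\kappa\cdot\mathbf 1_{U_c}(t).
$$
The first term on the right is invariant under $U_{c-1}$, on which $\chi_v$ is non-trivial. It therefore does not contribute, and $\alpha_v(\phi_c,\chi_v)=\kappa\vol(U_c)$. The stated formula follows from \eqref{eq:czero} and $[U_0:U_c]=q^c/L(1,\eta)$.

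For $j\geq1$ we have $\OO_{v,j}^\times=\OO_{M_v}^\times(1+\varpi_v^j\OO_{K_v})$. If $v$ ramifies, the conductor exponent of $\chi_v$ is even, because the even steps of the unit filtration of $K_v^\times$ are represented by $\OO_{M_v}^\times$. If $v$ splits, the two components of $\chi_v$ have the same conductor. In all cases the conductor is thus $\varpi_v^c\OO_{K_v}$, which has norm $q^{2c}$.
\end{proof}

\begin{proposition}\label{prop:absolute}
We have $P_1(\varphi)\neq0$, and $|z(\chi)|^2=\Lambda_A(\chi)$ for all $\chi\in X$. In particular $z(\chi)\neq0$.
\end{proposition}

\begin{proof}
At the bad and the archimedean places the component of $\varphi_\chi$ is $\varphi_v$, and $\alpha_v(\varphi_v,\chi_v)$ is non-zero and independent of $\chi$. For split places this follows from \eqref{eq:kirillov}. For inert places it holds because $\chi_v=1$ and $\varphi_v$ is $\TT(M_v)$-invariant. Now \eqref{eq:waldspurger} and Lemma \ref{lem:local} show that $P_1(\varphi)\neq0$ and
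$$
|z(\chi)|^2=\prod_{v\ \rm good}q_v^{c_v(\chi)}\cdot\frac{L(\half,\pi_K\otimes\chi)}{L(\half,\pi_K)}=\Lambda_A(\chi).\qedhere
$$
\end{proof}

\subsection{Rationality of periods}

\begin{lemma}\label{lem:choices}
The function $z$ does not depend on $\varphi_\infty$. Any change of the other choices in section \ref{sec:test} multiplies $z$ by a character of the group $X$.
\end{lemma}

\begin{proof}
For a fixed finite component, $P_\chi$ is a $\TT(M_\infty)$-invariant continuous linear form in the archimedean component. Such forms are proportional, so $\varphi_\infty$ cancels in \eqref{eq:z}. So do the Haar measure and the scaling of $\varphi_f$.

The pair $K\subseteq B$ is unique up to isomorphism by the Skolem--Noether theorem, and $\Pi^B$ occurs with multiplicity one in the space of automorphic forms. The identifications in (i) are unique up to $\TT(M_v)$, and up to $U_{v,0}$ for almost all $v$. Those in (ii) are unique up to the normalizer of $\TT(M_v)$. The non-trivial coset of this normalizer contains the Atkin--Lehner element, which preserves the line of new vectors. Hence a change of choices replaces all the vectors $\varphi_\chi$ by $\Pi^B(t)\varphi_\chi$, up to a common scalar, with one $t\in\TT(\Adeles_f)$ independent of $\chi$. This multiplies $z(\chi)$ by $\chi(t)^{-1}$.
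\end{proof}

\begin{proposition}\label{prop:rational}
We have $\sigma(z(\chi))=z(\chi^\sigma)$ for all $\chi\in X$.
\end{proposition}

\begin{proof}
Identify $\GG(M_\infty)$ with $\PGL_2(M_\infty)$ and $\TT(M_\infty)$ with the diagonal torus. Let $C_\infty$ be the standard maximal connected compact subgroup and $d$ the number of archimedean places of $M$. The coefficient module of $\Pi$ is
$$
V=\bigotimes_{\iota:M\to\CC}V_\iota,
$$
where $V_\iota$ is the space of harmonic polynomials of some degree $j_\iota$ on the trace zero part of $B\otimes_{M,\iota}\CC$. Evaluation at a non-zero element of $K$ of trace zero defines a non-zero $\TT$-invariant linear form $\ell$ on $V$.

Consider the direct limit over compact open subgroups $\mathcal U$ of the spaces
\begin{equation}\label{eq:cohomology}
H^d\bigl(\GG(M)\backslash\GG(\Adeles)/C_\infty\mathcal U,\,V\bigr).
\end{equation}
Let $\mathcal H$ be the subspace of classes which are invariant under $\pi_0(\GG(M_\infty))$ and have the Hecke eigenvalues of $\Pi$ at almost all places. By Matsushima's formula, or by \cite{harder} if $B$ is split, and by strong multiplicity one,
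$$
\mathcal H=H^d(\mathfrak g,C_\infty;\Pi_\infty\otimes V)^{\pi_0}\otimes\Pi_f^B.
$$
The first factor is a line. Indeed, the local cohomology vanishes in degree zero. In degree one it has dimension one at a complex place, and it is the regular representation of $\pi_0$ at a real place. Let $\omega_\infty$ be a product of local cocycles spanning this line.

By Lemma \ref{lem:basechange} (a), $\sigma$ fixes $\Pi_f$ up to isomorphism, and therefore $j_{\sigma\iota}=j_\iota$. So $\sigma$ induces a $\sigma$-linear automorphism of $V$ which commutes with $\GG(M)$ and satisfies $\ell\circ\sigma=\sigma\circ\ell$. The resulting $\sigma$-linear automorphism of the limit of the spaces \eqref{eq:cohomology} commutes with $\pi_0\times\GG(\Adeles_f)$ and preserves $\mathcal H$. It thus preserves the line $\mathcal H^{\mathcal K}$, which is spanned by $\omega=\omega_\infty\otimes\varphi_f$. Write $\sigma\omega=u\,\omega$ with $u\in\CC^\times$.

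For compact open $\mathcal V\subseteq\TT(\Adeles_f)$, the quotient
$$
\TT(M)\backslash\TT(\Adeles)/(C_\infty\cap\TT(M_\infty))\mathcal V
$$
is a compact manifold of dimension $d$, which we orient invariantly. Given $\omega'\in\mathcal H$, take $\mathcal V$ small and pull $\omega'$ back to this manifold. Apply $\ell$, multiply by the locally constant function $\chi$, and evaluate on the fundamental class. Finally multiply by the volume of $\mathcal V$ for a rational-valued Haar measure. The result $I_\chi(\omega')$ is independent of $\mathcal V$. As it is defined in singular cohomology, it satisfies
$$
\sigma(I_\chi(\omega'))=I_{\chi^\sigma}(\sigma\omega').
$$
Computing in de Rham cohomology, we find
$$
I_\chi(\omega_\infty\otimes\phi_f)=P_\chi(\varphi_\infty^0\otimes\phi_f)\qquad(\phi_f\in\Pi_f^B).
$$
Here $\varphi_\infty^0$ is obtained by evaluating $\omega_\infty$ on a suitably scaled basis of $\mathfrak t/(\mathfrak t\cap\mathfrak c)$ and applying $\ell$, where $\mathfrak t$ and $\mathfrak c$ are the Lie algebras of $\TT(M_\infty)$ and $C_\infty$. It does not depend on $\chi$ or $\phi_f$.

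The invariant linear form at infinity is the Hecke integral at $s=\half$, and it does not vanish on $\varphi_\infty^0$. This is the non-vanishing of the archimedean modular symbol for $\GL(2)\times\GL(1)$, see \cite{hida}, or \cite{sun} for general rank. The symbol is $\pi_0$-invariant here, so it is non-zero on the $\pi_0$-invariant line. By Lemma \ref{lem:choices} we may take $\varphi_\infty=\varphi_\infty^0$. Then
$$
\sigma\left(\frac{P_\chi(\varphi_\chi)}{P_1(\varphi)}\right)
=\sigma\left(\frac{I_\chi(g_\chi\omega)}{I_1(\omega)}\right)
=\frac{u\,I_{\chi^\sigma}(g_\chi\omega)}{u\,I_1(\omega)}
=\frac{P_{\chi^\sigma}(\varphi_\chi)}{P_1(\varphi)}.
$$
The characters $\chi$ and $\chi^\sigma$ have the same kernel, and the claim follows.
\end{proof}

\subsection{Normalization of the square root}

\begin{proof}[Proof of Theorem \ref{thm:root}]
Let $\gamma\in G$ normalize $A$ and $A'$. It acts on the extension $K/M$ and on $X$. It fixes $\Pi$, which is a base change from $F$. Transporting all the choices of section \ref{sec:test} along $\gamma$, we obtain another set of choices for $K/M$ and $\Pi$. The associated function $z'$ satisfies $z'(\chi^\gamma)=z(\chi)$. By Lemma \ref{lem:choices}, $z'/z$ is a character of $X$. Therefore
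\begin{equation}\label{eq:transport}
\chi\longmapsto z(\chi^\gamma)/z(\chi)\quad\text{is a character of }X.
\end{equation}

For $\gamma\in A'\setminus A$ this says that $z(\chi^{-1})/z(\chi)$ is a character of $X$. It is trivial on the elements of order two, so it is the square of a character $s$ of $X$. Define
$$
r(\chi)=s(\chi)z(\chi).
$$
Then $r(\chi^{-1})=s(\chi)^{-1}s(\chi)^2z(\chi)=r(\chi)$. Any character $s$ of $X$ satisfies $\sigma(s(\chi))=s(\chi^\sigma)$, so (b) follows from Proposition \ref{prop:rational}. The same proposition, applied to complex conjugation, gives $z(\chi^{-1})=\overline{z(\chi)}$. With Proposition \ref{prop:absolute} we obtain
$$
r(\chi)^2=r(\chi)r(\chi^{-1})=z(\chi)z(\chi^{-1})=\Lambda_A(\chi),
$$
which is (a).

For general $\gamma$, the function $e_\gamma(\chi)=r(\chi^\gamma)/r(\chi)$ is a character of $X$ by \eqref{eq:transport}. By (b) it satisfies $e_\gamma(\chi^{-1})=e_\gamma(\chi)$, so its values are $\pm1$. It is therefore trivial on elements of odd order, and $e_\gamma(\chi)=e_\gamma(\chi_2)$. This is (c).
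\end{proof}

\section{Applications to Artin Twists and Elliptic Curves}\label{sec:applications}

\subsection{Orthogonal twists}

\begin{theorem}\label{thm:main}
Let $N/F$ be admissible for $\pi$, with Galois group $G$, and let $k\supseteq\QQ(\pi)$ be a number field. Then $\Lambda_G(\theta)$ is a square in $k^\times$ for every $\theta\in\RO^0_k(G)$.
\end{theorem}

Theorem \ref{intro:main} is the case $\theta=\rho-\det\rho-(\dim\rho-1)\cdot1$ and $k=\QQ(\pi,\rho)$.

\begin{proof}
First let $\theta$ be an elementary character of a solvable subgroup $U\subseteq G$. We claim that $\Lambda_U(\theta)=y^2$ for some $y\in k(\theta)$. For type (I) this is Proposition \ref{prop:hyperbolic}.

For type (II) apply Theorem \ref{thm:root} with $A'=U$, and put $y=r(\chi)$. Then $y^2=\Lambda_A(\chi-1)=\Lambda_U(\theta)$. If $\sigma$ fixes $\theta$, then $\chi^\sigma=\chi^{\pm1}$, so $\sigma$ fixes $y$.

For type (III) we may assume $\theta\neq0$. Apply Theorem \ref{thm:root} to $A\subseteq A'$, and put $y=r(\chi)/r(\chi_2)$. Then $y^2=\Lambda_A(\chi-\chi_2)=\Lambda_U(\theta)$. The character $\Ind_A^U\chi$ is the only irreducible character with positive multiplicity in $\theta$. So an automorphism $\sigma$ which fixes $\theta$ also fixes $\Ind_A^U\chi$. Then $\chi^\sigma=\chi^\gamma$, and hence $\chi_2^\sigma=\chi_2^\gamma$, for some $\gamma\in U$. Parts (b) and (c) of Theorem \ref{thm:root} give $\sigma(y)=y$. This proves the claim.

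By Proposition \ref{prop:equivariance} (c) and inductivity,
$$
\Lambda_G\bigl(\Ind_U^G\Tr_{k(\theta)/k}\theta\bigr)=\operatorname{Norm}_{k(\theta)/k}(y)^2.
$$
Hence $\Lambda_G$ maps $J_k(G)$ into the squares of $k^\times$.

Now let $\theta\in\RO^0_k(G)$ be arbitrary. Proposition \ref{prop:equivariance} (c) shows that $\Lambda_G(\theta)\in k^\times$. By Theorem \ref{thm:induction} an odd power of $\Lambda_G(\theta)$ is a square in $k^\times$. Therefore $\Lambda_G(\theta)$ is itself a square.
\end{proof}

\subsection{Elliptic curves}

Let $E$ be an elliptic curve over $F$ with a non-zero invariant differential $\omega$. For a finite extension $M/F$ with $L(E/M,1)$ finite and non-zero, the analytic order of the Tate--Shafarevich group is
\begin{equation}\label{eq:sha}
\Sha(E/M)=\frac{L(E/M,1)\cdot|D_M|^{1/2}\cdot|E(M)_{\rm tors}|^2}
{\prod_{w\mid\infty}\int_{E(M_w)}|\omega|_w\cdot\prod_{w\nmid\infty}c_w\,|\omega/\omega_w|_w}.
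\end{equation}
Here $D_M$ is the discriminant, $c_w$ is the Tamagawa number and $\omega_w$ is a N\'eron differential. At complex places we use twice the Lebesgue measure. This is the order predicted by the conjecture of Birch and Swinnerton-Dyer \cite{tate}.

We say that $E$ corresponds to $\pi$ if the local parameters of $\pi$ at all finite places are those of $E$, in the unitary normalization. Then $\QQ(\pi)=\QQ$, and the primes of bad reduction are those dividing $\nn$.

\begin{theorem}\label{thm:sha}
Suppose that $E/F$ corresponds to $\pi$ and that $N/F$ is admissible for $\pi$. Let $M=N^H$ be an intermediate field of degree $n$ over $F$. Let $F_\delta$ be the quadratic \'etale $F$-algebra attached to $\delta=\det\Ind_H^G1$. Then
\begin{equation}\label{eq:shaquotient}
\frac{\Sha(E/M)}{\Sha(E/F)^{n-2}\cdot\Sha(E/F_\delta)}
\end{equation}
is the square of a rational number.
\end{theorem}

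\begin{proof}
The character $\theta=\Ind_H^G1-\delta-(n-1)\cdot1$ lies in $\RO^0_\QQ(G)$. By the conductor-discriminant formula, the $L$-values and discriminants in \eqref{eq:shaquotient} combine to $\Lambda_G(\theta)$. This is a rational square by Theorem \ref{thm:main}. The torsion terms are squares.

The archimedean integrals cancel, since all infinite places split completely. At every finite place either $E$ has good reduction or $N/F$ is unramified. So N\'eron differentials remain N\'eron differentials after base change, and the factors $|\omega/\omega_w|_w$ cancel as well.

It remains to treat the Tamagawa numbers above a bad prime $v$ of $F$. Let $c(f)$ be the Tamagawa number over the unramified extension of $F_v$ of degree $f$. It is the number of fixed points of the $f$-th power of Frobenius on the geometric component group. Either Frobenius acts on this group with order at most two, or the group is a Klein four group and Frobenius has order three. In the latter case $c(f)\in\{1,4\}$. In both cases $c(f)$ modulo squares depends only on the parity of $f$.

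Let $n_1$ and $n_2$ be the numbers of primes of $M$ above $v$ of odd and of even residue degree. Then $\prod_{w\mid v}c_w$ equals $c(1)^{n_1}c(2)^{n_2}$ up to a square. We have $n_1\equiv n\pmod2$ and $(-1)^{n_2}=\delta(v)$. So the square class of this product depends only on $n$ and $\delta$. The same computation for $F$ and $F_\delta$ shows that the Tamagawa numbers contribute a square to \eqref{eq:shaquotient}.
\end{proof}

\begin{corollary}\label{cor:sha}
Let $E/\QQ$ be an elliptic curve. Let $N$ be a Galois number field, unramified at the primes of bad reduction, with $L(E/N,1)\neq0$. Assume one of the following:
\begin{itemize}
\item[(i)] $N$ is totally real. In this case put $F=\QQ$.
\item[(ii)] $N$ is a CM field containing an imaginary quadratic field $F$.
\end{itemize}
Then \eqref{eq:shaquotient} is a rational square for every field $M$ between $F$ and $N$. If the Sylow $2$-subgroups of $\Gal(N/F)$ are not cyclic, then $\Sha(E/N)$ is a rational square.
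\end{corollary}

\begin{proof}
The curve $E$ is modular \cite{bcdt}. In case (i) the extension $N/F$ is admissible by Remark \ref{rmk:bc}.

In case (ii) every field $M$ between $F$ and $N$ is a quadratic extension of a totally real field. So base change to $M$ exists by Remark \ref{rmk:bc} and \cite{langlands}. It is cuspidal unless $E$ has complex multiplication by a subfield of $N$. This cannot happen, since the field of complex multiplication ramifies at a prime of bad reduction. Hence $N/F$ is admissible for the cohomological representation attached to $E/F$. In both cases Theorem \ref{thm:sha} applies.

If the Sylow $2$-subgroups of $G=\Gal(N/F)$ are not cyclic, then $n=|G|$ is even and the regular representation has trivial determinant. For $M=N$ the denominator of \eqref{eq:shaquotient} is then $\Sha(E/F)^n$. The number $\Sha(E/F)$ is rational, by the theory of modular symbols for $E$ and, in case (ii), for its quadratic twist. So the denominator is a rational square.
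\end{proof}

This proves Theorem \ref{intro:sha}. For the special case mentioned there, recall that a group with cyclic Sylow $2$-subgroups has a normal $2$-complement, and is therefore solvable by the odd order theorem.

\begin{corollary}\label{cor:all}
In the situation of Corollary \ref{cor:sha}, suppose that the Birch--Swinnerton-Dyer formula holds for all quadratic twists of $E$ over $\QQ$, including $E$ itself, whose central value is non-zero. Then in case {\rm(i)} the number $\Sha(E/M)$ is a rational square for every subfield $M\subseteq N$. In case {\rm(ii)} the number $\Sha(E/N)$ is a rational square.
\end{corollary}

\begin{proof}
Let $M'\subseteq N$ be $\QQ$, a quadratic field or a biquadratic field, with $L(E/M',1)\neq0$. The Weil restriction of $E/M'$ is isogenous to a product of quadratic twists of $E$, all with non-zero central value. The Birch--Swinnerton-Dyer formula is invariant under isogeny \cite{tate} and under Weil restriction \cite{milne}. So it holds for $E/M'$, and $\Sha(E/M')$ is a square by \cite{cassels}.

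It thus suffices to see that $F$ and the factors of $F_\delta$ are such fields. The non-vanishing was noted in section \ref{sec:values}, and in case (i) there is nothing more to prove. In case (ii) we take $M=N$. The determinant $\delta$ of the regular representation is invariant under all automorphisms of $\Gal(N/F)$. If $\delta\neq1$, then $F_\delta$ is a quartic Galois CM field containing $F$, and so it is biquadratic.
\end{proof}

\begin{remark}
By Kolyvagin's theorem, an elliptic curve over $\QQ$ with non-zero central value has Selmer corank zero. The hypothesis of Corollary \ref{cor:all} is therefore a case of the main theorem of the preprint \cite{openai}, which gives the full Birch--Swinnerton-Dyer formula over $\QQ$ whenever the Selmer corank at some prime is at most one.
\end{remark}

\end{document}
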